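\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[List edge colourings of multigraphs]{The List Edge Colouring Conjecture up to a polylogarithmic term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The List Edge Colouring Conjecture asserts that $\chi'_l(G)=\chi'(G)$ for every multigraph $G$. Kahn proved that $\chi'_l(G)=(1+o(1))\chi'(G)$. We show that every multigraph with $m$ edges and $\chi'(G)\geq 2$ satisfies
$$\chi'_l(G)\leq \chi'(G)+O\left(\log^5\chi'(G)\cdot\log m\right).$$
The same bound holds with the fractional chromatic index in place of $\chi'(G)$. It follows that in majority edge colourings with any tolerance, and in defective edge colourings, passing from a common palette to arbitrary lists costs only a polylogarithmic number of extra colours. The proof uses iterated rounding in the matching polytope to colour all edges outside a subgraph of small arboricity, and then an alternating path argument to turn small arboricity into small maximum degree.
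\end{abstract}

\maketitle

\section{Introduction}

Let $G=(V,E)$ be a finite multigraph without loops and let $f$ assign a positive integer to each vertex. An \emph{$f$-colouring} of $G$ is an edge colouring in which no colour appears more than $f(v)$ times at any vertex $v$. The least number of colours in such a colouring is denoted by $\chi'(G,f)$. Given a list assignment $L:E\to 2^C$, an \emph{$L$-colouring} gives every edge $e$ a colour from $L(e)$. We write $\chi'_l(G,f)$ for the least integer $\ell$ such that an $f$-colouring can be chosen from any lists of size $\ell$. For $f\equiv 1$ we obtain proper edge colourings, the chromatic index $\chi'(G)$ and the list chromatic index $\chi'_l(G)$. Other constant functions $f$ give the \emph{defective} or \emph{frugal} edge colourings~\cite{defective,frugal}, while $f(v)=\lfloor\alpha d(v)\rfloor$ gives the \emph{$\alpha$-majority} edge colourings of~\cite{majority23}.

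Majority edge colourings from lists were introduced by Kalinowski, Pil\'sniak and Stawiski~\cite{list_maj}. P\k{e}ka{\l}a and Przyby{\l}o~\cite{PP} proved that lists of size $r+1$ suffice for a $1/r$-majority edge colouring of any graph with minimum degree at least $2r^2-2r$, which is close to the bound they had without lists. Their argument splits the vertices and reduces the problem to proper colourings of a bipartite graph, where lists cost nothing.

\begin{theorem}[Galvin~\cite{galvin}]
Every bipartite multigraph $G$ satisfies $\chi'_l(G)=\chi'(G)$.
\end{theorem}

The general question behind such results is how far $\chi'_l(G,f)$ can exceed $\chi'(G,f)$ for an arbitrary $G$ and $f$. Vertex splitting reduces this to the case $f\equiv 1$, see Section~\ref{SectionMain}. That case is the subject of the following conjecture from the 1970s; see~\cite{BKW} for its history.

\begin{conjecture}[List Edge Colouring Conjecture]\label{LECC}
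Every multigraph $G$ satisfies $\chi'_l(G)=\chi'(G)$.
\end{conjecture}

Borodin, Kostochka and Woodall~\cite{BKW} showed that $\chi'_l(G)\leq 3\Delta/2$, where $\Delta$ is the maximum degree. For simple graphs, the bounds of Kahn~\cite{Kahn96} and of H\"aggkvist and Janssen~\cite{HJ} were improved by Molloy and Reed~\cite{MR} to $\Delta+O(\Delta^{1/2}\log^4\Delta)$. In multigraphs, dense sets of odd order form a second obstruction. The right benchmark is then the \emph{fractional chromatic index}, which by a theorem of Edmonds~\cite{Edmonds} equals
$$\chi'^*(G)=\max\left\{\Delta,\ \max_{S}\frac{2|E[S]|}{|S|-1}\right\}.$$
Here $S$ ranges over the vertex sets of odd size at least $3$, and $E[S]$ is the set of edges with both ends in $S$. Without lists, this benchmark is almost attained, by the proof of the Goldberg--Seymour Conjecture.

\begin{theorem}[Chen, Jing and Zang~\cite{CJZ}]\label{ThGS}
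Every multigraph $G$ satisfies $\chi'(G)\leq\max\{\Delta+1,\lceil\chi'^*(G)\rceil\}$. In particular, $\chi'(G)\leq \chi'^*(G)+1$.
\end{theorem}

With lists, it is attained asymptotically; see also~\cite{IS} for an algorithmic version.

\begin{theorem}[Kahn~\cite{Kahn00}]\label{ThKahn}
For multigraphs, $\chi'_l(G)=(1+o(1))\chi'^*(G)$ as $\chi'^*(G)\to\infty$.
\end{theorem}

Our main result bounds the error by a polylogarithmic term.

\begin{theorem}\label{ThMain}
There is an absolute constant $K$ such that every multigraph $G$ with $m$ edges and $k=\lceil\chi'^*(G)\rceil\geq 2$ satisfies
$$\chi'_l(G)\leq k+K\log^5k\cdot\log m.$$
\end{theorem}

As $k\leq\chi'(G)\leq m$, Conjecture~\ref{LECC} thus holds for all multigraphs up to an additive term $O(\log^6m)$. Unlike the earlier bounds, ours depends on the size of $G$, though weakly. It sharpens Theorem~\ref{ThKahn} whenever $\log m=o(k/\log^5k)$. For simple graphs it improves on the bound of Molloy and Reed whenever $\log m=o(\Delta^{1/2}/\log\Delta)$. It also extends to every $f$, and hence to majority and defective edge colourings.

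\begin{corollary}\label{CorF}
If $G$ has $m$ edges and $k=\chi'(G,f)\geq 2$, then
$$\chi'_l(G,f)\leq k+K\log^5k\cdot\log m.$$
\end{corollary}

The proof of Theorem~\ref{ThMain} has two parts. In the first, each colour reserves a \emph{bundle} of edges, which is a union of several matchings. The bundles are halved repeatedly until single matchings remain, while the edges not reserved are kept fractionally colourable from the colours still to come. One halving of any number of disjoint bundles spoils only a sparse set of edges, so we halve as many bundles at once as possible. After some preliminaries in Section~\ref{SectionPolytope}, this is carried out in Sections~\ref{SectionHalving}--\ref{SectionPartial}. It leaves an uncoloured subgraph of small arboricity, which may still contain large stars. In the second part, Section~\ref{SectionBalance}, we spread the uncoloured edges evenly among the vertices. The two parts are combined in Section~\ref{SectionMain}, and the last section contains further remarks.

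\section{Sparse sets and the matching polytope}\label{SectionPolytope}

Throughout the proof, $G=(V,E)$ is a multigraph with $m$ edges and $n$ vertices, none of them isolated, so $n\leq 2m$. We set
$$k=\lceil\chi'^*(G)\rceil\geq 2,\qquad \lambda=\lceil\log_2k\rceil+1.$$
All constants hidden in the $O$-notation are absolute. By $E(v)$ we denote the set of edges incident with $v$. For $z\in\mathbb{R}^E$ and $F\subseteq E$ we write $z(F)=\sum_{e\in F}z_e$, and $\one_F$ is the indicator vector of $F$. Products, quotients and inequalities of vectors are understood coordinatewise.

We measure all errors by their \emph{density}. For a nonnegative $z\in\mathbb{R}^E$ and for $F\subseteq E$, put
$$\|z\|=\max_{\emptyset\neq W\subseteq V}\frac{z(E[W])}{|W|},\qquad \|F\|=\|\one_F\|.$$
The density is monotone, subadditive and positively homogeneous.

\begin{observation}\label{ObsOrient}
If $F$ can be oriented with all out-degrees at most $c$, then $\|F\|\leq c$. If $\|z\|\leq c$, then $G$ has an orientation in which the edges leaving any vertex have total $z$-weight at most $2c$.
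\end{observation}

\begin{proof}
The first statement is immediate. For the second, every nonempty $W\subseteq V$ contains a vertex $v$ with $z(E(v)\cap E[W])\leq 2c$. Starting from $W=V$, orient these edges away from $v$, remove $v$ from $W$, and repeat.
\end{proof}

Let $P$ be the set of all nonnegative $x\in\mathbb{R}^E$ such that
\begin{align}
x(E(v))&\leq 1 &&\text{for every } v\in V,\label{EqVertex}\\
x(E[S])&\leq (|S|-1)/2 &&\text{for every } S\subseteq V \text{ of odd size}.\label{EqOdd}
\end{align}
This is the matching polytope of $G$~\cite{Edmonds}. For $F\subseteq E$ and $b>0$, we have $\one_F/b\in P$ exactly when the multigraph $(V,F)$ has fractional chromatic index at most $b$. If $x\in P$, then $\|x\|\leq 1/2$, and every $x'$ with $0\leq x'\leq x$ belongs to $P$.

The next lemma is a local form of the standard uncrossing argument, cf.~\cite{LRS}.

\begin{lemma}\label{LemRank}
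Let $x\in P$ and $Y=\{v\in V: x(E(v))\geq 1/2\}$. Let $W\subseteq V$ and let $F\subseteq E[W]$ be a set of edges on which $x$ is positive. Then the coefficient vectors of those inequalities \eqref{EqVertex} and \eqref{EqOdd} which are tight at $x$, restricted to $F$, span a space of dimension at most $2|W\cap Y|$.
\end{lemma}

\begin{proof}
We first restrict all vectors to the support of $x$. Call a vertex or an odd set \emph{tight} if its inequality is tight at $x$; in particular, every one-element set is a tight odd set. Two sets \emph{cross} if they intersect and neither contains the other. Let $\mathcal{L}$ be a maximal family of pairwise non-crossing tight odd sets. Let $\mathcal{V}$ be the space spanned by the vectors $\one_{E[S]}$ with $S\in\mathcal{L}$ and $\one_{E(v)}$ with $v$ tight.

We claim that $\one_{E[S]}\in\mathcal{V}$ for every tight odd set $S$. If not, choose a counterexample $S$ crossing the fewest members of $\mathcal{L}$. By maximality of $\mathcal{L}$, it crosses some $S'\in\mathcal{L}$. According as $|S\cap S'|$ is odd or even, consider the first or the second of the inequalities
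\begin{align*}
\one_{E[S]}+\one_{E[S']}&\leq \one_{E[S\cap S']}+\one_{E[S\cup S']},\\
\one_{E[S]}+\one_{E[S']}&\leq \one_{E[S\smallsetminus S']}+\one_{E[S'\smallsetminus S]}+\sum_{v\in S\cap S'}\one_{E(v)}.
\end{align*}
The two new sets on its right-hand side are odd. Take the scalar product with $x$. The left-hand side gives $(|S|+|S'|-2)/2$, and the right-hand side gives at most this value by \eqref{EqVertex} and \eqref{EqOdd}. So all constraints occurring on the right are tight, and the two sides agree on the support of $x$. One of the two new sets is therefore also a counterexample. However, it does not cross $S'$, and each member of $\mathcal{L}$ which crosses it also crosses $S$, since that member is contained in $S'$, contains $S'$ or is disjoint from $S'$. This contradicts the choice of $S$ and proves the claim.

Now restrict the vectors to $F$. Tight vertices belong to $Y$, so they contribute at most $|W\cap Y|$ nonzero vectors. The vector of $S\in\mathcal{L}$ depends only on the trace $S\cap W$, and vanishes unless this trace has at least two elements. The traces are pairwise non-crossing. Hence the maximal ones are disjoint, and a nonempty maximal trace $Z$ contains at most $|Z|-1$ traces of size at least two. A tight odd set $S$ satisfies $\sum_{v\in S}x(E(v))\geq |S|-1$, so it has at most one vertex outside $Y$. Thus $|Z|-1\leq |Z\cap Y|$, and $\mathcal{L}$ contributes at most $|W\cap Y|$ further vectors.
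\end{proof}

We shall round vectors $q\in[0,1]^E$, where $q_e=1$ means that the edge $e$ is reserved. Several conditions have to be preserved along the way, all of the following form. A \emph{test} is a map $T$ on $[0,1]^E$ given by
$$T(q)=(1-q)a+qb$$
for some nonnegative vectors $a,b\in\mathbb{R}^E$. We say that $q$ \emph{passes} $T$ if $T(q)\in P$. The vectors passing $T$ form a polytope. A test with values in $[0,1]^E$ is called a \emph{substitution}. If $T$ is a test and $\varphi$ is a substitution, then $T\circ\varphi$ is again a test.

\begin{corollary}\label{CorMove}
Suppose that $q$ passes a test $T$, and that $F\subseteq E[W]$ is a set of edges with $0<q_e<1$ for $e\in F$. Then there is a system of at most $2|W|$ homogeneous linear equations such that, for each of its solutions $d$ supported on $F$, the vector $q+\varepsilon d$ passes $T$ whenever $|\varepsilon|$ is small enough.
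\end{corollary}

\begin{proof}
For $e\in F$, either $T(q)_e>0$ or $a_e=b_e=0$. Apply Lemma~\ref{LemRank} to $x=T(q)$ and the edges of the first kind, and require $(b-a)d$ to be orthogonal to the resulting space. The tight inequalities are then unaffected, and the other ones survive a small perturbation.
\end{proof}

\section{Halving the bundles}\label{SectionHalving}

For a positive integer $B$, a \emph{$B$-bundle} is a set of edges which is a union of $B$ matchings, possibly empty ones. The next lemma halves many bundles simultaneously, at a cost which depends neither on their number nor on $B$. Set
$$\gamma=120\lambda\,\big(2\lambda\ln(n\lambda)+1\big)=O(\lambda^2\log m).$$

The proof alternates between passing to an extreme point of a polytope and discarding a little of the instance. This scheme goes back to Beck and Fiala~\cite{BF} and to Karmarkar and Karp~\cite{KK}. Cutting alternating paths and cycles into pieces is a familiar step in the rounding of matchings~\cite{AFK,CVZ}; see also~\cite{total} for a recent use of repeated halving in total colourings.

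\begin{lemma}\label{LemHalving}
Let $H_i$, $i\in I$, be pairwise disjoint $2B$-bundles with union $R$. Suppose we are given at most $\lambda$ tests, each passed by the constant vector $1/2$. Then there are $B$-bundles $H'_i\subseteq H_i$ with union $R'$, a set $F\subseteq R$ with $\|F\|\leq\gamma$, and a vector $u\in[0,1]^E$ passing all the tests, such that
$$u=1 \text{ on } R',\qquad u=0 \text{ on } R\smallsetminus(R'\cup F),\qquad u=1/2 \text{ on } E\smallsetminus R.$$
\end{lemma}

\begin{proof}
Partition each $H_i$ into $2B$ matchings and group these into $B$ pairs, each consisting of a red and a blue matching. The union of a pair splits into vertex-disjoint alternating paths and even cycles. All these paths and cycles are our initial \emph{pieces}. They are edge-disjoint.

Each piece $Q$ carries a number $s_Q\in[0,1]$, initially $1/2$. We let $u=s_Q$ on its red edges and $u=1-s_Q$ on its blue edges. Outside $R$ we keep $u=1/2$. To \emph{cut} an edge $e$ of $Q$ means to add $e$ to the set $F$, which is initially empty, to freeze the current value of $u_e$, and to replace $Q$ by the nontrivial components of $Q-e$, which inherit $s_Q$. Cutting does not change $u$. A piece and its edges are \emph{live} if $0<s_Q<1$.

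We proceed in rounds as long as live pieces exist, and $u$ passes the tests at all times. At the start of a round, let $d_v$ be the number of live edges at $v$, and let $W=\{v:d_v>0\}$. Give a live edge with ends $v,w$ the \emph{weight} $1/d_v+1/d_w$. These weights stay fixed during the round. The live edges with both ends in any vertex set $Z$ have total weight at most $|Z|$. Put $D=40\lambda$. The round consists of three steps.

First, cut every live edge of weight at least $1/D$. Such an edge has an end $v$ with $d_v\leq 2D$. Orienting it away from this end shows that the edges cut in this step have density at most $2D$.

Second, traverse each live piece and divide it greedily into \emph{blocks} of consecutive edges, each of weight in $[1/D,2/D)$, and one remainder of weight less than $1/D$. Any $j$ blocks have total weight at least $j/D$, so they cover at least $j/D$ vertices. By Hall's theorem we may assign each block to one of its vertices so that no vertex receives more than $D$ blocks. In each block, cut one edge incident with the assigned vertex. These edges have density at most $D$. Every live piece is now contained in the union of at most two blocks and one remainder, so its weight is less than $5/D$.

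Third, regard the numbers $s_Q\in[0,1]$ of the live pieces as variables. The choices for which $u$ passes all the tests form a nonempty polytope. Move to one of its extreme points. At most $2\lambda|W|$ pieces remain live. Indeed, otherwise some nonzero change of their variables would satisfy the equations of Corollary~\ref{CorMove} for all the tests, and we could move in both directions.

Let $d'_v$ be the number of live edges at $v$ after the round. Summing the weights of these edges, we obtain
$$\sum_{v\in W}\frac{d'_v}{d_v}\leq 2\lambda|W|\cdot\frac{5}{D}=\frac{|W|}{4}.$$
Hence $d'_v\leq d_v/2$ for at least half of the vertices of $W$. The potential $\Phi=\sum_{v\in W}\log_2(2d_v)$ therefore drops by at least $|W|/2$. As $d_v\leq\Delta\leq k$, we have $\Phi\leq\lambda|W|$, so this drop is at least $\Phi/(2\lambda)$. Initially $\Phi\leq n\lambda$, and $\Phi\geq 1$ while a live piece exists. There are thus at most $2\lambda\ln(n\lambda)+1$ rounds. Each adds at most $3D=120\lambda$ to $\|F\|$, so finally $\|F\|\leq\gamma$.

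At the end, $u$ takes values in $\{0,1\}$ on $R\smallsetminus F$. Let $H'_i=\{e\in H_i\smallsetminus F: u_e=1\}$. Two adjacent uncut edges from one pair of matchings lie in the same piece, so their values sum to $1$. Each pair thus contributes a matching to $H'_i$, and $H'_i$ is a $B$-bundle.
\end{proof}

\section{Disjoint bundles for many colours}\label{SectionBundles}

Think of $X_i$ as the set of edges whose lists contain the colour $i$, and let $x\in P$. We want disjoint $B$-bundles $H_i\subseteq X_i$ which look, to a few given tests, as if each edge $e\in X_i$ had been put in $H_i$ to the extent $Bx_e$. To find them, we serve two halves of the colours one after the other with bundles of twice the size, and then halve all these bundles together. The errors of the two halves add up, but the halving divides their sum by two.

Fix a real number $\tau\geq 1$, and set
$$c_0=2\lambda+2+5\tau,\qquad c_h=(1+1/\lambda)^h(c_0+h\gamma).$$

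\begin{lemma}\label{LemBundles}
Let $0\leq h<\lambda$ and $B\geq 1$ be integers. Let $X_i\subseteq E$, $i\in I$, be a finite family divided into $2^h$ groups so that each edge lies in at most $\tau$ sets from each group. Let $t_e$ be the number of $i\in I$ with $e\in X_i$. Suppose that $x\in P$ satisfies
\begin{equation}\label{EqSmall}
2^hB\tau x\leq\frac{1}{\lambda+h},
\end{equation}
and that we are given at most $\lambda-h$ tests, each passed by $p=Btx$. Then there are pairwise disjoint $B$-bundles $H_i\subseteq X_i$ with union $R$, and a vector $q\in[0,1]^E$ passing all the tests, such that
$$q=1 \text{ on } R\qquad\text{and}\qquad \|q-\one_R\|\leq c_h.$$
\end{lemma}

\begin{proof}
We use induction on $h$. Note that $p\leq 1/\lambda\leq 1/2$ by \eqref{EqSmall}.

\medskip\noindent\emph{The case $h=0$.}
If $B=1$, take empty bundles and $q=p$, for which $\|q\|\leq\tau/2$. Assume then that $b=B-1\geq 1$. Put $p'=btx$ and consider the substitution
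$$\varphi(z)=z+(1-z)\,\frac{p-p'}{1-p'}.$$
It satisfies $\varphi(p')=p$ and $z\leq\varphi(z)\leq z+2\tau x$.

Consider all families of nonnegative vectors $y^i$, $i\in I$, where $y^i$ is supported on $X_i$, which together with $z=\sum_iy^i$ satisfy the following conditions:
\begin{itemize}
\item[(a)] $z\leq 1$, and $y^i/b\in P$ for every $i$;
\item[(b)] $z$ passes $T\circ\varphi$ for every given test $T$;
\item[(c)] $z$ passes the test $z\mapsto z/(b\tau)$.
\end{itemize}
These families form a polytope, which contains the point $y^i=bx\one_{X_i}$. Take an extreme point of it. Let $F$ be the set of edges $e$ for which some $y^i_e$ is not an integer, and let $Y_i=\{v:y^i(E(v))\geq b/2\}$. By (c), each vertex lies in at most $2\tau$ of the sets $Y_i$.

Fix $W\subseteq V$. To each $e\in F\cap E[W]$ we attach one real parameter $d_e$. If $z_e<1$, we add $d_e$ to one positive coordinate $y^i_e$. If $z_e=1$, then at least two coordinates $y^i_e$ are positive, and we add $d_e$ to one of them and subtract it from another. In this way $z$ changes only at edges with $0<z_e<1$, and only positive coordinates of the vectors $y^i$ change. For small parameters, Corollary~\ref{CorMove} shows that (b) and (c) are preserved subject to at most $2(\lambda+1)|W|$ homogeneous linear equations. By Lemma~\ref{LemRank}, condition (a) is preserved subject to at most $\sum_i2|W\cap Y_i|\leq 4\tau|W|$ further ones. At an extreme point this system has no nonzero solution. Hence $|F\cap E[W]|\leq(2\lambda+2+4\tau)|W|$, that is, $\|F\|\leq 2\lambda+2+4\tau$.

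Let $H_i=\{e:y^i_e=1\}$ and $q=\varphi(z)$. By (a), the sets $H_i$ are disjoint and have fractional chromatic index at most $b$. They are therefore $B$-bundles by Theorem~\ref{ThGS}. The vector $q$ passes the given tests and equals $1$ on $R$. Finally, $q-\one_R\leq\one_F+2\tau x$, so $\|q-\one_R\|\leq\|F\|+\tau\leq c_0$.

\medskip\noindent\emph{The case $h\geq 1$.}
Split $I$ into sets $I_1,I_2$, each consisting of $2^{h-1}$ groups, and write $t=t^1+t^2$ accordingly. (Superscripts on vectors are indices.) Put
$$p^j=2Bt^jx,\qquad \pi=\frac{1}{\lambda+h},\qquad \pi'=\frac{\pi}{1-\pi}=\frac{1}{\lambda+h-1}.$$
Then $p=(p^1+p^2)/2$, and $p^1,p^2\leq\pi$ by \eqref{EqSmall}.

We serve $I_1$ first. Define a test $T_0$ and a substitution $\varphi_1$ by
$$T_0(z)=\frac{1-z}{1-p^1}\,x,\qquad \varphi_1(z)=\frac12\left(z+\frac{1-z}{1-p^1}\,p^2\right).$$
We have $T_0(p^1)=x$ and $\varphi_1(p^1)=p$. So $p^1$ passes $T_0$, and it passes $T\circ\varphi_1$ for every given test $T$. These are at most $\lambda-(h-1)$ tests. Apply the induction hypothesis to them, with $2B$, $x$ and the sets $X_i$, $i\in I_1$. We obtain disjoint $2B$-bundles with union $R_1$, and a vector $q^1$.

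Next we serve $I_2$. Put
$$x'=T_0(q^1)\in P,\qquad p'=2Bt^2x'=\frac{1-q^1}{1-p^1}\,p^2.$$
Then $x'$ vanishes on $R_1$, and
\begin{equation}\label{EqSecond}
2^hB\tau x'\leq\pi',\qquad p'\leq(1-q^1)\pi'.
\end{equation}
In particular $q^1\leq 1-p'$, so
$$\varphi_2(z)=z+(1-z)\,\frac{q^1}{1-p'}$$
is a substitution. Since $\varphi_2(p')/2=(p'+q^1)/2=\varphi_1(q^1)$, the vector $p'$ passes the test $z\mapsto T(\varphi_2(z)/2)$ for every given $T$. Apply the induction hypothesis to these tests, with $2B$, $x'$ and the sets $X_i\smallsetminus R_1$, $i\in I_2$. Condition \eqref{EqSmall} holds by \eqref{EqSecond}, and the vector playing the role of $p$ is $p'$, because $x'$ vanishes on $R_1$. We obtain disjoint $2B$-bundles whose union $R_2$ is disjoint from $R_1$, and a vector $q^2$.

Let $R^*=R_1\cup R_2$ and $q^*=\varphi_2(q^2)$. Then $q^*/2$ passes the given tests. Moreover $q^*=1$ on $R^*$, since $q^2=1$ on $R_2$, while $q^1=1$ and $p'=0$ on $R_1$. As $p'\leq\pi'\leq 1/\lambda\leq 1/2$, we have $q^*\leq q^2+(1+2/\lambda)q^1$. Using this outside $R^*$, we get
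\begin{equation}\label{EqSum}
\|q^*-\one_{R^*}\|\leq(2+2/\lambda)\,c_{h-1}.
\end{equation}

Finally, apply Lemma~\ref{LemHalving} to all the $2B$-bundles and to the tests $u\mapsto T(q^*u)$, which are passed by the constant vector $1/2$. We obtain $B$-bundles $H_i$ with union $R\subseteq R^*$, a set $F$ and a vector $u$. The vector $q=q^*u$ passes the given tests, equals $1$ on $R$, and satisfies
$$q-\one_R\leq\tfrac12\,(q^*-\one_{R^*})+\one_F.$$
By \eqref{EqSum}, we conclude that $\|q-\one_R\|\leq(1+1/\lambda)c_{h-1}+\gamma\leq c_h$.
\end{proof}

\section{Partial colourings with a sparse remainder}\label{SectionPartial}

With $B=1$, Lemma~\ref{LemBundles} assigns matchings to a fraction of order $1/\lambda$ of the colours. We now iterate it, using a single test which says that the remaining colours still suffice fractionally.

\begin{lemma}\label{LemPartial}
Let $L$ be an assignment of lists of size $k$. Suppose that the colours are divided into groups so that every list contains at least $\tau/3$ and at most $\tau$ colours from each group. Then $G$ has a proper partial $L$-colouring whose set $U$ of uncoloured edges satisfies
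$$\|U\|=O(\lambda^2\tau+\lambda^5\log m).$$
\end{lemma}

\begin{proof}
Put $c=3(c_0+\lambda\gamma)=O(\tau+\lambda^3\log m)$, so that $c_h\leq c$ for all $h<\lambda$. We use up the groups in steps. At any time, each edge is \emph{coloured}, \emph{abandoned} or \emph{active}. Let $A$ be the set of active edges, let $j$ be the number of unused groups, and let $\ell_e$ be the number of colours of $L(e)$ in these groups. Thus $j\tau/3\leq\ell_e\leq j\tau$. We maintain the condition
\begin{equation}\label{EqInvariant}
x:=\one_A/\ell\in P.
\end{equation}
Initially $A=E$ and $\ell\equiv k$, so \eqref{EqInvariant} holds. Also $j\leq k$, since each list meets every group.

Suppose that $j\geq 6\lambda$. Choose an integer $h\geq 0$ with $j/(12\lambda)<2^h\leq j/(6\lambda)$, and note that $h<\lambda$. Let $I$ consist of the colours from some $2^h$ unused groups, and let $X_i=\{e\in A:i\in L(e)\}$ for $i\in I$. Condition \eqref{EqSmall} holds with $B=1$, because
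$$2^h\tau x\leq\frac{3\cdot 2^h}{j}\leq\frac{1}{2\lambda}.$$
Let $t$ and $p=tx$ be as in Lemma~\ref{LemBundles}. By \eqref{EqInvariant}, the vector $p$ passes the test $T(z)=(1-z)x/(1-p)$. For active edges we have
\begin{equation}\label{EqFuture}
T(z)_e=\frac{1-z_e}{\ell_e-t_e}.
\end{equation}
Lemma~\ref{LemBundles} yields disjoint matchings $H_i\subseteq X_i$ with union $R$, and a vector $q$ which passes $T$, equals $1$ on $R$ and satisfies $\|q-\one_R\|\leq c$. We colour the edges of $H_i$ with $i$.

It remains to round $q$. By Observation~\ref{ObsOrient}, we may orient $G$ so that the edges of $E\smallsetminus R$ leaving any vertex have total $q$-weight at most $2c$. Consider the polytope of all $z\in[0,1]^E$ which satisfy these $n$ inequalities in place of $q$, equal $1$ on $R$, and pass $T$. It contains $q$. Let $z$ be an extreme point of it. For any $W\subseteq V$, only $|W|$ of the $n$ inequalities can involve edges of $E[W]$. Hence, by Corollary~\ref{CorMove}, at most $3|W|$ edges of $E[W]$ have $0<z_e<1$. The edges of $E\smallsetminus R$ with $z_e=1$ have density at most $2c$.

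We abandon all edges of $A\smallsetminus R$ with $z_e>0$. They form a set of density at most $2c+3$. The edges which stay active have $z_e=0$, and their new value of $\ell_e$ is $\ell_e-t_e$. By \eqref{EqFuture}, the new vector $x$ is at most $T(z)\in P$, so \eqref{EqInvariant} is preserved.

Each step multiplies $j$ by at most $1-1/(12\lambda)$ and leaves it positive. After $O(\lambda^2)$ steps we therefore reach $1\leq j<6\lambda$. At that point $\one_A\leq 6\lambda\tau x$, so $\|A\|\leq 3\lambda\tau$. Since $U$ consists of the abandoned and the active edges, $\|U\|=O(\lambda^2c)$.
\end{proof}

\section{From a sparse remainder to small degrees}\label{SectionBalance}

A sparse set of uncoloured edges may contain every edge at some vertex, so a few spare colours are not yet enough to finish. The following lemma removes this difficulty. It is independent of the previous sections. Its proof grows an alternating forest, as in the classical search for augmenting paths, for every colour at once.

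\begin{lemma}\label{LemBalance}
Let $c$ be a positive integer and let $L$ be an assignment of lists of size at least $\Delta$. Suppose that $G$ has a proper partial $L$-colouring whose uncoloured edges can be oriented with all out-degrees at most $c$. Then $G$ has a proper partial $L$-colouring in which every vertex is incident with at most $7c+\log_2m$ uncoloured edges.
\end{lemma}

\begin{proof}
Consider all proper partial $L$-colourings together with orientations of their uncoloured edges having out-degrees at most $c$. We call the oriented uncoloured edges \emph{arcs}, and write $b(u)$ for the number of arcs entering $u$. Choose a colouring and an orientation with the fewest arcs and, subject to this, with the least $\sum_ub(u)^2$. Let $M=\max_ub(u)$. It suffices to show that $M\leq 6c+\log_2m$, so assume that $M>6c$.

For a colour $i$, an \emph{$i$-arc} is an arc whose list contains $i$. An \emph{$i$-path} is a path $u_0,z_1,u_1,\ldots,z_j,u_j$ with $j\geq 0$ such that the colour $i$ is missing at $u_0$ and, for $1\leq r\leq j$, the edge from $z_r$ to $u_{r-1}$ is an $i$-arc directed in this way, while the edge $z_ru_r$ is coloured $i$. To \emph{switch} this path, colour its arcs with $i$, uncolour its other edges, and direct each of the latter from $z_r$ to $u_r$. This gives a proper partial $L$-colouring in which $i$ is missing at $u_j$. All out-degrees are preserved. If $j\geq 1$, then $b(u_0)$ drops by one, $b(u_j)$ grows by one, and the other in-degrees are unchanged. Our extremal choice thus implies the following two properties of every $i$-path.
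\begin{itemize}
\item[(P1)] $b(u_j)\geq b(u_0)-1$.
\item[(P2)] If there is an $i$-arc from $z$ to $u_j$ and $i$ is missing at $z$, then $z=u_0$.
\end{itemize}
Indeed, if (P1) failed, then switching would decrease $\sum_ub(u)^2$. If (P2) failed, then $z$ would lie outside the path, and after switching we could colour one more arc.

Let $V_s=\{u:b(u)\geq M-s\}$. For every colour $i$ occurring in the lists, we grow a rooted forest $F_i$ in stages $s=0,1,2,\ldots$. Some of its vertices, including all roots, are called \emph{outer}. Stage $s$ begins by adding as roots all vertices of $V_s$ at which $i$ is missing and which are not roots yet. Then, as long as there is an $i$-arc from a vertex $z$ outside $F_i$ to an outer vertex, we add this arc and the edge $zu'$ coloured $i$, and declare $u'$ to be outer.

This procedure is well defined. At all times the colour $i$ is missing at the roots, the other vertices of $F_i$ are matched within $F_i$ by edges coloured $i$, and the path in $F_i$ from a root to an outer vertex is an $i$-path. So the edge $zu'$ exists by (P2), its end $u'$ is new to $F_i$, and so is each added root. By (P1), all vertices which are outer at the end of stage $s$ belong to $V_{s+1}$.

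Consider the forests at the end of stage $s$. Let $a_s(u)$ be the number of colours $i$ for which $u$ is an outer vertex of $F_i$ but not a root, and let $A_s=\sum_ua_s(u)$. Then $A_s$ is the total number of coloured edges in all the forests, and hence $A_s\leq m$.

Let $e$ be an arc from $z$ to a vertex $u\in V_s$. If $u$ is not outer in $F_i$, then $i$ is one of the $d(u)-b(u)$ or fewer colours present at $u$. The $a_s(u)$ colours counted above are also present at $u$, and $i$ is not among them. As $|L(e)|\geq d(u)$, the vertex $u$ is therefore outer in $F_i$ for at least $a_s(u)+b(u)$ colours $i\in L(e)$. For each such colour, $z$ belongs to $F_i$, since the stage has ended. Moreover, $z$ lies in a component of $F_i$ having at least one edge: if $z$ is a root, then by (P2) its component contains $u$.

A component with $j\geq 1$ coloured edges has $2j+1\leq 3j$ vertices. There are thus at most $3A_s$ pairs $(z,i)$ such that $z$ lies in a component of $F_i$ having an edge. Each vertex $z$ is the tail of at most $c$ arcs, so
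\begin{equation}\label{EqCount}
\sum_{u\in V_s}b(u)\big(a_s(u)+b(u)\big)\leq 3cA_s.
\end{equation}
For $s=0$ this gives $A_0\geq 1$. For $s\geq 1$, all vertices with $a_{s-1}(u)>0$ belong to $V_s$, and $a_s\geq a_{s-1}$. Hence \eqref{EqCount} gives $(M-s)A_{s-1}\leq 3cA_s$. It follows that $A_s\geq 2A_{s-1}$ for $1\leq s\leq M-6c$, and so $2^{M-6c}\leq m$.
\end{proof}

\section{Proper and majority edge colourings from lists}\label{SectionMain}

We finish by setting aside a few random colours for the last edges, as is usual in this area, cf.~\cite{MR}. We use the Chernoff Bound in the following form: if $Z$ is binomial with mean $\mu$, then $\mathbf{Pr}(|Z-\mu|>\mu/2)\leq 2e^{-\mu/12}$. For $m\geq 2$ and $\mu\geq 100\ln m$, this probability is less than $1/m$.

\begin{proof}[Proof of Theorem~\ref{ThMain}]
Put $\mu_0=\lceil 100\ln m\rceil$. If $k<\mu_0$, then greedy colouring gives $\chi'_l(G)\leq 2\Delta-1<k+\mu_0$. So assume that $k\geq\mu_0$.

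Consider first any lists of size $k$. Put $N=\lfloor k/\mu_0\rfloor$ and $\mu=k/N$, so that $\mu_0\leq\mu\leq 2\mu_0$. Place each colour in one of $N$ groups, uniformly and independently. There are $mN\leq m^2$ pairs consisting of a list and a group, and $2m^2e^{-\mu/12}<1$. So, with positive probability, each list has between $\mu/2$ and $3\mu/2$ colours in each group. Lemma~\ref{LemPartial} with $\tau=3\mu/2$ then gives a proper partial colouring whose uncoloured edges have density $O(\lambda^5\log m)$. We apply Observation~\ref{ObsOrient} and Lemma~\ref{LemBalance} to it. This shows that there is an integer $D=O(\lambda^5\log m)$, independent of the lists, such that any lists of size $k$ admit a proper partial colouring leaving at most $D$ uncoloured edges at each vertex. We may assume that $D\geq\mu_0$.

Now let all lists have size $k+6D$. Declare each colour \emph{spare} independently with probability $4D/(k+6D)$. With positive probability, every list contains between $2D$ and $6D$ spare colours. Choose $k$ colours which are not spare from each list, and take a partial colouring from these shorter lists as above. Every uncoloured edge is adjacent to at most $2D-2$ other uncoloured edges, so the colouring can be completed greedily with the spare colours. Thus $\chi'_l(G)\leq k+6D$, and the theorem follows since $\lambda=O(\log k)$.
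\end{proof}

The corollary follows by vertex splitting, as used for majority colourings in~\cite{majority23,PP}. Here the splitting is guided by an optimal colouring without lists.

\begin{proof}[Proof of Corollary~\ref{CorF}]
Take an $f$-colouring of $G$ with $k$ colours. Replace each vertex $v$ by $f(v)$ copies, and distribute the edges at $v$ so that edges of the same colour go to different copies. The resulting multigraph $G'$ has $m$ edges and $\chi'(G')\leq k$. Every proper edge colouring of $G'$ is an $f$-colouring of $G$, so $\chi'_l(G,f)\leq\chi'_l(G')$. If $G'$ is a matching, we are done. Otherwise $2\leq\lceil\chi'^*(G')\rceil\leq k$, and Theorem~\ref{ThMain} applies to $G'$.
\end{proof}

In particular, suppose that a multigraph with $m$ edges has an $\alpha$-majority edge colouring with $k\geq 2$ colours. Then it has one from any lists of size at least $k+K\log^5k\cdot\log m$, whatever its degrees and the tolerance $\alpha$ are.

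\section{Concluding remarks}

Noel~\cite{Noel} recently showed that the list total chromatic number $\chi''_l(G)$ can exceed the total chromatic number $\chi''(G)$, and asked how large the gap can be. By the standard inequalities $\chi''_l(G)\leq\chi'_l(G)+2$ and $\chi'(G)\leq\chi''(G)$, Theorem~\ref{ThMain} shows that this gap is $O(\log^6m)$ for every multigraph with $m\geq 2$ edges.

We have not tried to optimise the powers of the logarithms. It would be more interesting to remove the dependence on $m$. This enters through the number of rounds in Lemma~\ref{LemHalving}, the number of stages in Lemma~\ref{LemBalance}, and the random divisions of the colours in Section~\ref{SectionMain}. The last of these seems the most serious, since for very large $m$ no single division of the colours need be balanced on all the lists. The following weakening of Conjecture~\ref{LECC} is a natural next step.

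\begin{conjecture}
There is a constant $K$ such that every multigraph $G$ with $\chi'(G)\geq 2$ satisfies $\chi'_l(G)\leq\chi'(G)+K(\log_2\chi'(G))^K$.
\end{conjecture}

\end{document}
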